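\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On finite generation and stable models in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
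Passing from a locally stable family to a stable one requires finite
generation of a canonical ring. We prove finite generation of adjoint
rings in every dimension and every positive characteristic, for klt pairs
that remain log canonical under small perturbations. The proof uses
neither resolution of singularities nor any Frobenius splitting
hypothesis. Flips, log canonical models of pairs of general type,
nonvanishing and base point freeness follow for this class of pairs.

The theorem applies to every log canonical boundary on a smooth variety.
It also shows that every projective locally stable family with smooth
generic fiber of general type has a stable model. The existence of a
locally stable model for a given generic fiber is not proved here.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Compact moduli spaces of varieties of general type are built from
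canonical models. One starts with a family $X\to C$ over a curve which is
\emph{locally stable}, meaning that $(X,X_c)$ is log canonical for every
closed point $c$, and takes $\Proj$ of its relative canonical ring.
In characteristic zero this ring is finitely generated, for klt generic
fiber, by \cite{BCHM}; see \cite{KolFam} for the resulting moduli theory.

In characteristic $p$, Hu--Zong \cite{HZ} and Benozzo--Posva \cite{BP}
have studied the behavior of local stability under base change. The
passage from locally stable to stable families has been out of reach
beyond small dimensions. The inductive proofs of finite generation
depend on log resolutions and on Kawamata--Viehweg vanishing, and the
latter is false. Its usual substitute, a Frobenius splitting, need not
exist on a klt singularity.

We give a proof of finite generation which uses none of these tools and
does not restrict adjoint rings to divisors. It studies the limit of
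the infinitesimal neighborhoods of a moving point on the affine cone.

\subsection{The main theorem}

Let $k$ be algebraically closed of characteristic $p>0$.

\begin{definition}\label{def:uklt}
A pair $(X,\Delta)$ is \emph{uniformly klt} if, for every effective
Cartier divisor $D$, the pair $(X,\Delta+\varepsilon D)$ is log canonical
for some $\varepsilon>0$.
\end{definition}

Such a pair is klt. Conversely, a klt pair with a log resolution is
uniformly klt, and so is a strongly $F$-regular pair
(Corollary~\ref{cor:permanence}). The definition itself involves only
discrepancies of divisors.

\begin{theorem}\label{thm:main}
Let $X\to Z$ be a projective morphism to an affine variety over $k$, and
let $(X,\Delta)$ be log canonical. Assume that $(X,\Delta_0)$ is
uniformly klt for some $\Delta_0$. If $H_1,\dots,H_s$ are ample
$\Q$-divisors and $L_i$ is a Cartier divisor $\Q$-linearly equivalent to a
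positive multiple of $K_X+\Delta+H_i$, then
\[
 \bigoplus_{m_1,\dots,m_s\ge0}H^0(X,m_1L_1+\dots+m_sL_s)
\]
is a finitely generated $k$-algebra.
\end{theorem}

There is no condition on $p$, on the dimension, or on Cartier indices.
If $X$ is smooth, the assumption on $\Delta_0$ holds with $\Delta_0=0$.

\begin{corollary}\label{cor:mmp}
Let $(X,\Delta)$ be uniformly klt and projective over an affine
variety $Z$.
\begin{enumerate}
\item[(i)] If $D$ is a nef $\Q$-Cartier divisor and $D-(K_X+\Delta)$ is
nef and big, then $D$ is semiample.
\item[(ii)] If $H$ is ample and $K_X+\Delta+H$ is pseudoeffective, then
$K_X+\Delta+H$ is $\Q$-linearly equivalent to an effective divisor.
\item[(iii)] If $K_X+\Delta$ is big, its log canonical model exists and is
uniformly klt. In particular, flips of uniformly klt pairs exist and are
uniformly klt.
\item[(iv)] If $-(K_X+\Delta)$ is ample, the multisection ring of any
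finite set of Cartier divisors is finitely generated.
\end{enumerate}
\end{corollary}

For families, log canonicity of the fiber pairs is all that is needed.

\begin{theorem}[Stable models]\label{thm:stable}
Let $X\to C$ be a flat projective locally stable family over a smooth
curve, with smooth geometrically integral generic fiber of general type.
Then the relative canonical ring is finitely generated. Its $\Proj$,
denoted by $X^{\mathrm{can}}\to C$, is locally stable and has relatively
ample canonical divisor. If $C'\to C$ is a finite cover of smooth curves
and $X\times_CC'\to C'$ is locally stable, then the canonical model of the
latter family is $X^{\mathrm{can}}\times_CC'$.
\end{theorem}

\subsection{Relation to previous work}

In characteristic zero, Theorem~\ref{thm:main} is due to
Birkar--Cascini--Hacon--McKernan \cite{BCHM}; Cascini--Lazi\'c \cite{CL}
gave a proof avoiding the minimal model program. In characteristic $p$,
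the published results known to us concern threefolds
\cite{HX,Bir,BW,HW5} and special classes of fourfolds \cite{HW4,Wal}.
The report \cite{JS} sketches resolution of singularities in large
characteristic and mentions an anonymous Lean project proving it in all
characteristics. We use neither. Wherever log resolutions exist, our
results cover all klt pairs.

Several ingredients come from earlier work. The log discrepancy of a real
valuation is defined as in Canton \cite{Can}, who builds on a formula of
Cascini--Musta\c t\u a--Schwede; it is closely related to Temkin's K\"ahler
seminorm \cite{Tem}. Nearly orthogonal $p$-bases appear in
\cite{GR,Tem}. Lemma~\ref{lem:valuation} adapts Berkovich's construction
of points of a spectrum \cite[Chapter~1]{Ber}. The sum of two filtrations
in Section~\ref{sec:curves} is borrowed from Xu--Zhuang \cite{XZ}, and
Frobenius roots \cite{BMS} are used there as in \cite{Mus,CTX}. The last
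step rests on theorems of Keel \cite{Keel}, Koll\'ar \cite{KolQuot} and
Cascini--Tanaka \cite{CT}. In spirit, the argument is an algebraic
counterpart of the production of sections from noncollapsing in
Donaldson--Sun \cite{DS}.

\subsection{Outline of the proof}

Let $S$ be the section ring of a big adjoint divisor. When a point of
$\Spec S$ moves along an arc, the powers of its ideal have flat limits.
These form a filtration compatible with every $p^{-e}$-linear map of $S$.
A maximality argument turns such a filtration into a valuation of bounded
log discrepancy. The klt condition then bounds its value on one fixed
element $c\in S$, uniformly in the arc.

A dimension count now shows that $c$ is congruent, modulo a fixed
Frobenius power of the ideal of the point, to an integral combination of
sections of higher but \emph{bounded} degree. This happens exactly when
the point does not lie in the open unit ball of the cone. Cramer's rule
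converts this criterion into a finite max--min formula for the asymptotic
order of vanishing. The positive part of the divisor is therefore a nef
$\Q$-Cartier divisor $M$ on a birational model.

The same congruences show that the total space of $M^{-1}$ contains
enough complete curves, and that connected chains of such curves are
bounded. In characteristic $p$ these two properties force semiampleness.

\subsection{Organization}

Section~\ref{sec:prelim} compares divisorial and real valuations.
Section~\ref{sec:filtrations} introduces the filtrations.
Section~\ref{sec:zariski} constructs $M$, and Section~\ref{sec:curves}
studies complete curves. The main theorem is proved in
Section~\ref{sec:proof}. Section~\ref{sec:consequences} gives the
applications and states what remains open.

\section{Preliminaries and conventions}\label{sec:prelim}

Varieties are integral and quasi-projective. In a pair $(X,\Delta)$, the
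variety $X$ is normal, $\Delta$ is an effective $\Q$-divisor, and
$K_X+\Delta$ is $\Q$-Cartier. The letters $q,Q$ denote powers of $p$
greater than one. An additive map $\psi$ is \emph{$q^{-1}$-linear} if
$\psi(g^qf)=g\psi(f)$. Valuations are real and, on function fields,
trivial on $k$. A valuation \emph{on $X$} is a valuation of $k(X)$ with a
center on $X$. For a $\Q$-Cartier divisor $D$, we write $v(D)$ for the
value of a local equation. We freely use smooth projective alterations on
which a given divisor has simple normal crossings \cite{dJ}.

\subsection{Log discrepancies of real valuations}

Let $K/k$ be a function field of dimension $n$, with a nonzero top form
$\omega$ and Cartier operator $\mathcal C$. For $q=p^e$ put
$\Phi_q(f)=\mathcal C^e(f\omega)/\omega$. If $K=k(X)$ and
$K_X=\dv\omega$, then for every Weil divisor $D$,
\begin{equation}\label{eq:trace}
 \Phi_q\,H^0\bigl(X,(1-q)K_X+qD\bigr)\subset H^0(X,D).
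\end{equation}
A $p$-basis $g_1,\dots,g_n$ defines $q^{-1}$-linear maps $\pi_\nu$ by
\[
 f=\sum_{\nu\in[0,q)^n}\pi_\nu(f)^q\,g^\nu .
\]
For $\omega=d\log g=\bigwedge dg_i/g_i$ one has
$\pi_\nu(f)=\Phi_q(fg^{-\nu})$. For $\omega=dg=\bigwedge dg_i$ one has
$\pi_\nu(f)=\Phi_q(f\prod g_i^{q-1-\nu_i})$.

Define $\lambda_v(\omega)\in(-\infty,\infty]$ by
\begin{equation}\label{eq:lambda}
 (1-1/q)\,\lambda_v(\omega)
 =\sup\{\,v(f)/q-v(\Phi_qf):\Phi_qf\ne0\,\}.
\end{equation}
This is independent of $q$. Indeed, if $N_q$ is the supremum, then
$N_{pq}=N_p+N_q/p$, because multiplying $f$ by a $q$-th power gives
$\Phi_qf$ any prescribed nonzero value. Directly from the definition,
\[
 \lambda_v(h\omega)=\lambda_v(\omega)+v(h),\qquad
 \lambda_v(d\log g)\ge0.
\]
For a valuation on $X$, set
\[
 A_{X,\Delta}(v)=\lambda_v(\omega)-v(\dv\omega+\Delta).
\]
For a prime divisor $E$, choose $g$ to consist of a uniformizer and lifts
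of a $p$-basis of $k(E)$. Then $\lambda_E(d\log g)=0$, so
$A_{X,\Delta}(E)$ is the usual log discrepancy.

\begin{proposition}\label{prop:density}
If $(X,\Delta)$ is log canonical, then $A_{X,\Delta}(v)\ge0$ for every
valuation $v$ on $X$.
\end{proposition}

\begin{proof}
Suppose that $A_{X,\Delta}(v)<0$. Put $K=k(X)$ and fix a small rational
$\varepsilon>0$. Say that a map $\psi$ \emph{loses at most $a$} if
$v(\psi f)\ge v(f)-a$ for all $f$.

\emph{Step 1: a good $p$-basis.}
Every $K^p$-linear functional on $K$ has the form
$f\mapsto\Phi_p(hf)^p$. Since $\lambda_v<\infty$, all $K^p$-linear maps
have finite loss. Take a chain $K=K_0\supset\dots\supset K_n=K^p$ of
degree-$p$ extensions. Let $\partial\ne0$ be a derivation of $K_{i-1}/K_i$,
and choose $g_i$ nearly minimizing $v(\partial g_i)-v(g_i)$. Then
$D=(g_i/\partial g_i)\partial$ has arbitrarily small loss. So does
$1-D^{p-1}$, the projection onto $K_i$ killing $g_i,\dots,g_i^{p-1}$.
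The composite of these projections is $f\mapsto\pi_0(f)^p$. We may thus
arrange that $\lambda_v(d\log g)\le\varepsilon$.

\emph{Step 2: Taylor series.}
By \eqref{eq:lambda},
$v(\pi_\nu(f)^qg^\nu)\ge v(f)-q\varepsilon$. Let
$\mathcal T\colon K\to K[[z_1,\dots,z_n]]$ be the Taylor homomorphism
with $g_i\mapsto g_i(1+z_i)$. Modulo $(z_1^q,\dots,z_n^q)$ it is
$\sum\pi_\nu(f)^qg^\nu(1+z)^\nu$. Taking $|\mu|<q\le p|\mu|$ shows that
the coefficient of $z^\mu$ has value at least $v(f)-p\varepsilon|\mu|$.
Put $\rho=2p\varepsilon$, and let $v_\rho$ be the Gauss extension of $v$
with $v_\rho(z_i)=\rho$. Then $\mathcal Tf$ converges for $v_\rho$, and
its constant term is strictly dominant.

\emph{Step 3: a divisorial valuation.}
Choose an affine neighborhood $U$ of the center of $v$ on which
$N(\dv(d\log g)+\Delta)=\dv h$. Then $v(h)/N\ge-A_{X,\Delta}(v)$.
Write $K=k(g,\theta)$, with $G(g,\theta)=0$ and $G\in k[g,Y]$
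irreducible. Let $\Sigma\subset k[g,Y]$ be a finite set consisting of
$\partial G/\partial Y$ and of numerators and denominators for $h$ and for
nonzero generators of $\cO(U)$. For a truncation $\theta'$ of
$\mathcal T\theta$ and $a\in\Sigma\cup\{G\}$, expand
\[
 a\bigl(g(1+z),\theta'+Y\bigr)=\sum_ja_j(z)Y^j,\qquad a_j\in K[z].
\]
As the truncation gets longer, all $v_\rho(a_j)$ stay bounded below and
$v_\rho(G_0)\to\infty$. For $a\in\Sigma$, the constant term
$a(g,\theta)$ of $a_0$ is eventually strictly dominant.

Fix a long truncation. There is a rational multiple $v'$ of a divisorial
valuation on $U$ which is as close as we wish to $v$ on the finitely many
coefficients involved. To obtain it, pass to an alteration on which these
functions have simple normal crossing divisors, and take a monomial
valuation with nearby rational weights. By Hensel's lemma, $\sum G_jY^j$
has a very small root $Y_0$ in the completion of $(K(z),v'_\rho)$. Embed
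$K$ in this completion by $g\mapsto g(1+z)$ and
$\theta\mapsto\theta'+Y_0$, and let $u$ be the induced valuation. It
agrees with $v'$ on each $a(g,\theta)$ with $a\in\Sigma$. Hence $u$ has a
center on $U$ and $u(h)=v'(h)>0$. It is a multiple of a divisorial
valuation, being a nontrivial restriction of one from a finite extension
of $K(z)$.

The derivation $D_i=g_i\partial/\partial g_i$ is the restriction of
$(1+z_i)\partial/\partial z_i$, so it loses at most $\rho$ for $u$. As
$\pi_0(f)^p=\prod_i(1-D_i^{p-1})f$, we get $\lambda_u(d\log g)\le n\rho$.
Therefore $A_{X,\Delta}(u)\le 2np\varepsilon-v'(h)/N$. This is negative
for small $\varepsilon$, a contradiction.
\end{proof}

\subsection{Uniformly klt pairs}

\begin{proposition}\label{prop:uklt}
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] $(X,\Delta)$ is uniformly klt.
\item[(ii)] For every effective Cartier divisor $D$ there is $C>0$ such
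that $v(D)\le C\,A_{X,\Delta}(v)$ for all valuations on $X$.
\item[(iii)] $A_{X,\Delta}(v)>0$ for every nontrivial valuation on $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Proposition~\ref{prop:density} gives (i)$\Leftrightarrow$(ii). For
(ii)$\Rightarrow$(iii), choose $D$ through the center.

Assume (iii). We may take $X=\Spec R$ and choose $c\in R$ such that
$\dv c\ge D$, the ring $R[1/c]$ is \'etale over $k[x_1,\dots,x_n]$, and
$N(\dv(dx)+\Delta)=\dv h$ with $h\in R[1/c]^\times$. If (ii) fails, there
are valuations with $v_i(c)=1$ and $A_{X,\Delta}(v_i)\to0$. Their limit
along an ultrafilter is a semivaluation $v$ on $R[1/c]$ with
\[
 v(\Phi_qf)\ge v(f)/q-(1-1/q)v(h)/N .
\]
The prime ideal $\{v=\infty\}$ is thus stable under all $\pi_\nu$. If it
were nonzero, it would contain a nonzero polynomial in $x$, and then a
nonzero constant. So $v$ is a nontrivial valuation with
$A_{X,\Delta}(v)\le0$, contrary to (iii).
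\end{proof}

\begin{corollary}\label{cor:permanence}
Strongly $F$-regular pairs, and klt pairs with a log resolution, are
uniformly klt. If $(X,\Delta)$ is uniformly klt, then so are
\begin{enumerate}
\item[(i)] $(X,\Delta+\varepsilon E)$, for an effective $\Q$-Cartier $E$
and small $\varepsilon$;
\item[(ii)] its base change to a larger algebraically closed field;
\item[(iii)] $(X\times\mathbb A^1,\Delta\times\mathbb A^1+
(1-\varepsilon)X\times\{0\})$, for $0<\varepsilon\le1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Strong $F$-regularity survives small perturbations and implies klt
\cite{HaraW}. On a log resolution, choose \'etale coordinates $x_i$
adapted to the boundary, one of which vanishes at the center of $v$. Then
$\lambda_v(dx)\ge\sum v(x_i)$ gives $A_{X,\Delta}(v)>0$.

Part (i) follows from Proposition~\ref{prop:uklt}(ii). For (ii) and
(iii), let $u$ be a nontrivial valuation upstairs and $v=u|_{k(X)}$. The
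operator $\Phi_q$ of $\omega$, respectively of $\omega\wedge d\log z$,
restricts to that of $\omega$ on $k(X)$. Hence the log discrepancy of $u$
is at least $A_{X,\Delta}(v)$. This suffices if $v$ is nontrivial. If $v$
is trivial, the pair is log smooth at the center of $u$.
\end{proof}

\section{Admissible filtrations and flat limits}\label{sec:filtrations}

\subsection{The section ring}\label{ssec:setup}

Until the end of Section~\ref{sec:curves}, the field $k$ is uncountable,
$(X,\Delta)$ is uniformly klt, and $X$ is projective over the affine
variety $Z=\Spec H^0(X,\cO_X)$. We fix a big Cartier divisor $L$ and a
rational $r>0$ such that $H=L/r-K_X-\Delta$ is ample. Put
\[
 S=\bigoplus_{m\ge0}H^0(X,mL)z^m\subset K=k(X)(z),\qquad d=\dim X+1 .
\]
After replacing $L$ by a multiple, $S_1$ contains a $p$-basis
$x_1,\dots,x_d$ of $K$. Let $P=k[x_1,\dots,x_d]$. From now on the maps
$\pi_\nu$ refer to this basis.

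There is a nonzero $c\in S_{m_0}$, with $m_0>0$, such that
\begin{equation}\label{eq:test}
 S[1/c]\text{ is \'etale over }P,\qquad
 c\,\pi_\nu(S)\subset S\quad\text{for all }q,\nu .
\end{equation}
Indeed, $S$ is the ring of functions on the normal variety
$\Spec_X\bigoplus_{m\ge0}\cO_X(mL)$. Since $L$ is big, we can choose $c$
so that its nonvanishing locus is affine and \'etale over $P$, and so
that $\dv c\ge\dv(dx)$. Then \eqref{eq:test} holds because the Cartier
operator preserves regular forms. The map $c\pi_\nu$ sends $S_m$ to
$S_{m_0+(m-|\nu|)/q}$, understood as zero when the index is not an integer.

\subsection{From filtrations to valuations}

A \emph{filtration} is a function $w\colon S\to[0,\infty]$ with
$w(0)=\infty$, $w(f+g)\ge\min(w(f),w(g))$ and $w(fg)\ge w(f)+w(g)$. It is
\emph{$a$-admissible} if
\[
 w(\psi f)\ge w(f)/q-a
\]
for every $q$ and every $q^{-1}$-linear map $\psi\colon S\to S$. The
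function $\bar w(f)=\lim w(f^N)/N$ is a filtration with $\bar w\ge w$. It
is \emph{radical}, meaning that $\bar w(f^N)=N\bar w(f)$. For a valuation
$u$ of $K$ which is nonnegative on $S$, put
\[
 \mu(u)=\inf\{\,u(s)/m:0\ne s\in S_m,\ m>0\,\}.
\]
The singularities of $(X,\Delta)$ enter the proof only through the next
lemma.

\begin{lemma}\label{lem:valuation}
There is $C_0\ge1$ such that the following holds for every $a$-admissible
filtration $w$ with $0\le a\le2d$.
\begin{enumerate}
\item[(i)] $w(cf)\ge\bar w(f)-a$ for all $f\in S$.
\item[(ii)] If $g\in cS$ and $\bar w(g)<\infty$, there is a valuation $u$
of $K$ with $u\ge w$ on $S$ and $u(g)=\bar w(g)$, such that
\[
 u(c)\le C_0(1+\mu(u)),\qquad
 u(h)\le C_0(1+\mu(u))(1+\deg h)\quad(0\ne h\in P).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $cf=c\pi_0(f^q)$, we have $w(cf)\ge w(f^q)/q-a$. Letting
$q\to\infty$ proves (i). Consequently $w'=\bar w$ satisfies
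\begin{equation}\label{eq:star}
 w'(\psi(cf))\ge(w'(f)-a)/q-a\quad\text{for all }q,\psi,f .
\end{equation}

For a radical filtration $w'$ and $s$ with $w'(s)<\infty$, define
\[
 w'_s(f)=\lim_{N\to\infty}\bigl(w'(fs^N)-Nw'(s)\bigr).
\]
This increasing limit is a radical filtration with $w'_s\ge w'$. The
element $s$ is \emph{multiplicative} for it, with unchanged value:
$w'_s(fs)=w'_s(f)+w'(s)$. Elements that were multiplicative stay so, with
unchanged values. Property \eqref{eq:star} is inherited, since
$s^N\psi(cf)=\psi(cfs^{qN})$.

Consider the radical filtrations that dominate $\bar w_g$, satisfy
\eqref{eq:star}, and make $g$ multiplicative with value $\bar w(g)$.
Zorn's lemma gives a maximal one, $u$. Then $u_s=u$ whenever
$u(s)<\infty$, so $u$ is a semivaluation, and $u(c)\le u(g)<\infty$. If
the prime ideal $\{u=\infty\}$ were nonzero, it would contain some
$0\ne h\in P$. Take $q>\deg h$ and a monomial $x^\nu$ of $h$. Applying
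\eqref{eq:star} to $\psi=c\pi_\nu$ and $f=c^{q-1}h$ would give
$u(c^2)=\infty$. Hence $u$ is a valuation. After clearing denominators by
$q$-th powers, \eqref{eq:star} gives
\begin{equation}\label{eq:starstar}
 u(\psi f)\ge\bigl(u(f)-u(c)-a\bigr)/q-a\qquad(f\in K).
\end{equation}
With $\psi=c\pi_\nu$ and $f=h$ as above, this yields
$u(h)\le(q+1)(u(c)+a)$. We may take $q\le p(1+\deg h)$. It remains to
bound $u(c)$.

Let $v=u|_{k(X)}$. It has a center on $X$ because $u\ge0$ on $S_0$.
Choose $N$ such that $N/r$ and $N\Delta$ are integral and $NH$ is Cartier
and globally generated. Take $\theta\in H^0(NH)$ generating at the center
of $v$, so that $v(\theta)=-Nv(H)$. Since $L$ is big, there are $j_0>0$
and nonzero $\theta_e\in H^0(j_0L-eK_X)$ for $0\le e<N$. Write
$q-1=Ni+e$ and put $j=iN/r+j_0$. As $\Delta\ge0$,
\[
 \Theta=\theta^i\theta_e\in H^0\bigl(jL+(1-q)K_X\bigr).
\]
Define $\psi(fz^{qm-j})=\Phi_q(\Theta f)z^m$ for $f\in k(X)$, and let
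$\psi$ vanish in the other degrees. Here $\Phi_q$ is attached to a form
$\omega$ with $\dv\omega=K_X$. By \eqref{eq:trace}, $\psi$ preserves $S$.
Now \eqref{eq:starstar} gives
\[
 (1-1/q)\lambda_v(\omega)\le a+\bigl(v(\Theta)+j\,u(z)+u(c)+a\bigr)/q .
\]
In the limit, $\lambda_v(\omega)\le a-v(H)+u(z)/r$. With
$\zeta=u(z)-v(L)$, this reads $A_{X,\Delta}(v)\le a+\zeta/r$.

A section $s\in S_m$ with divisor of zeros $D_s\ge0$ satisfies
$u(s)=v(D_s)+m\zeta$. Hence $\zeta\le\mu(u)$. By
Proposition~\ref{prop:uklt}(ii), with a constant $C$ depending only on
$D_c$,
\[
 u(c)=v(D_c)+m_0\zeta\le C\bigl(2d+\mu(u)/r\bigr)+m_0\mu(u).\qedhere
\]
\end{proof}

\subsection{Flat limits}

Let $F=k((t^{\mathbb R}))$ be the Hahn series field, with valuation
$\ord$, valuation ring $O$ and maximal ideal $\fm$. It is complete and
perfect, with residue field $k$. A \emph{point} is a $k$-algebra map
$y\colon S\to F$ with $y(c)\ne0$ and $y(S_0)\subset O$. It defines a
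maximal ideal $\fn\subset S[1/c]\otimes_kF$. Let $\fn^{[q]}$ be the ideal
generated by the $q$-th powers of its elements, and let $J_q(y)$ be the
quotient by $\fn^{[q]}$. By \eqref{eq:test}, $J_q(y)$ is a local
$F$-algebra with basis $x^\nu$, $\nu\in[0,q)^d$. The image of $f\in S$ is
\begin{equation}\label{eq:coordinates}
 \sum_\nu y(\pi_\nu f)^q\,x^\nu ,
\end{equation}
and multiplication by $f$ has determinant $y(f)^{q^d}$.

For an interval $I$, let $\Lambda_q^I(y)\subset J_q(y)$ be the $O$-span of
the images of the $S_m$ with $m\in I$. We omit $I$ when all degrees are
allowed. For bounded $I$ this module is finitely generated, since $S_m$ is
finite over the ring of $q$-th powers of $S_0$, which acts by scalars
in $O$.

If $y(S)\subset O$, we call $y$ \emph{integral} and define ideals of $S$ by
\[
 \fa_j(y)=S\cap\bigl(\fn^j+S\otimes\fm\bigr),\qquad
 I_q(y)=S\cap\bigl(\fn^{[q]}+S\otimes\fm\bigr).
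\]
Thus $I_q(y)$ is the preimage of $\fm\Lambda_q(y)$. Put
$w_y(f)=\sup\{j:f\in\fa_j(y)\}$.

\begin{lemma}\label{lem:limits}
Let $y$ be an integral point.
\begin{enumerate}
\item[(i)] $w_y$ is a $d$-admissible filtration, and
$\fa_{dq}(y)\subset I_q(y)\subset\fa_q(y)$.
\item[(ii)] Suppose that $y(S)\subset k[[\tau]]$ with $\tau=t^{1/\ell}$.
Then the $k[[\tau^q]]$-span $\Lambda^0$ of the image of $S$ is free of
rank $q^d$, and $S/I_q(y)=\Lambda^0/\tau^q\Lambda^0$.
\item[(iii)] Suppose that $y$ is a homomorphism
$\rho\colon S\to k[[\tau_1,\dots,\tau_e]]$ followed by a substitution
$\tau_i\mapsto a_i\in\fm$. Then $\bar w_y(f)\le\mult\rho(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideals $\fa_j$ are multiplicative, and
$\fn^{dq}\subset\fn^{[q]}\subset\fn^q$. Extend a $q^{-1}$-linear map
$\psi$ by $f\otimes a\mapsto\psi(f)\otimes a^{1/q}$. The extension
preserves $S\otimes\fm$. It maps $\fn^{q(j+d-1)}\subset(\fn^j)^{[q]}$ into
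$\fn^j$. This proves (i).

By \eqref{eq:test} and \eqref{eq:coordinates}, $\Lambda^0$ lies between
$\bigoplus k[[\tau^q]]x^\nu$ and $y(c)^{-q}$ times this module. Also
$\Lambda_q(y)=\Lambda^0\otimes O$. This proves (ii).

For (iii), substitute $\tau_i=a_i+U_i$. The resulting map
$S[1/c]\otimes F\to F[[U]]$ sends $\fn$ into $(U)$ and $S\otimes O$ into
$O[[U]]$, and it reduces to $\rho$ modulo $\fm$. Thus
$w_y\le\mult\circ\rho$, and the right side is radical.
\end{proof}

\section{The birational Zariski decomposition}\label{sec:zariski}

An \emph{arc} is a point $\gamma$ with values in $k((t))$. Put
\[
 \alpha(\gamma)=\inf\{\,\ord\gamma(s)/m:s\in S_m,\ m>0\,\}.
\]
This is finite, because $\gamma$ defines an arc in $X$ along which $L$ has
a local equation. For $\theta\in\mathbb R$ define a point by
$\gamma_\theta(s)=t^{m\theta}\gamma(s)$ for $s\in S_m$. It is integral
exactly when $\theta\ge-\alpha(\gamma)$. Rescaling degrees identifies
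$J_Q(\gamma_\theta)$ with $J_Q(\gamma)$. For $s\in S_m$ this gives
\begin{equation}\label{eq:rescale}
 s\in\Lambda_Q^I(\gamma_\theta)\iff
 s\in\sum_{j\in I}t^{(j-m)\theta}O\cdot S_j\quad\text{in }J_Q(\gamma).
\end{equation}

\subsection{Two uniform estimates}

\begin{proposition}\label{prop:inside}
If $\gamma$ is an arc and $\theta>-\alpha(\gamma)$ is rational, then
$w_{\gamma_\theta}(c)\le4C_0$.
\end{proposition}

\begin{proof}
Write $\alpha=\alpha(\gamma)$ and $w=w_{\gamma_\theta}$. Choose an integer
$\ell>1/(\alpha+\theta)$, and put
$\theta_1=\lceil-\ell\alpha\rceil/\ell<\theta$. With $\tau_1=t^{1/\ell}$,
define $\rho\colon S\to k[[\tau_1,\tau_2]]$ by
$\rho(s)=\gamma_{\theta_1}(s)\tau_2^m$ for $s\in S_m$. Setting
$\tau_2=t^{\theta-\theta_1}$ recovers $\gamma_\theta$. We have
\[
 \mult\rho(s)=m+\ell\ord\gamma_{\theta_1}(s),\qquad
 0\le\ell(\alpha+\theta_1)<1 .
\]
So some homogeneous $s$ has $\mult\rho(s)<2\deg s$. For $g=cs^N$ with $N$
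large, Lemma~\ref{lem:limits}(iii) gives $\bar w(g)\le3\deg g$. The
valuation $u$ of Lemma~\ref{lem:valuation}(ii) then has $\mu(u)\le3$.
Hence $w(c)\le u(c)\le4C_0$.
\end{proof}

\begin{proposition}\label{prop:sphere}
There is an integer $B>0$ such that, for every arc $\gamma$, every $Q$ and
every $m_1\ge0$,
\[
 cS\subset\Lambda_Q^{[m_1-d,\;m_1+BQ]}\bigl(\gamma_{-\alpha(\gamma)}\bigr).
\]
\end{proposition}

\begin{proof}
Let $\theta=i/\ell$ be in lowest terms, with
$\delta=\theta+\alpha(\gamma)>0$, and put $y=\gamma_\theta$. We require
\[
 \ell>d+\ord y(c)/\delta .
\]
The right side is bounded when $\theta$ stays in a compact subset of
$(-\alpha(\gamma),\infty)$. Hence such $\theta$ exist with $\delta$
arbitrarily small. Put $\tau=t^{1/\ell}$, $w=w_y$,
$\Lambda=\Lambda_q(y)$ and $\Lambda^I=\Lambda_q^I(y)$.

\emph{Step 1: $I_q(y)$ is homogeneous.}
For $s\in S_m$, the coordinates \eqref{eq:coordinates} of $y(c)^qs$ are the
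elements $y(c\pi_\nu s)^q$. They are integral, of order at least
$\delta(m-dq)$. Therefore
\begin{equation}\label{eq:conductor}
 y(c)^q\Lambda\subset\Lambda^{[0,dq]},\qquad
 S_m\subset I_q(y)\quad\text{for }m\ge\ell q .
\end{equation}
The point $y$ maps homogeneous elements of degree $m$ into
$\tau^{im}k((\tau^\ell))$. Grade $\bigoplus_\nu k((\tau^q))x^\nu$ by
$\mathbb Z/\ell q$, giving $x^\nu$ degree $|\nu|$ and $\tau^q$ degree
$qi'$, where $ii'\equiv1\pmod\ell$. By \eqref{eq:coordinates}, $S_m$ maps
into the part of degree $m$. Thus $\Lambda^0$ and $\tau^q\Lambda^0$ are
graded, and $I_q(y)$ is homogeneous for the degree modulo $\ell q$. By
\eqref{eq:conductor} it is homogeneous.

\emph{Step 2: high degrees vanish uniformly.}
Put $\varepsilon=1/(8C_0)$, $n_0=\lceil d!/\varepsilon^d\rceil$ and
$\mu_0=\min(1,1/(4n_0\varepsilon))$. We claim that every valuation
$u\ge w$ supplied by Lemma~\ref{lem:valuation}(ii) has $\mu(u)\ge\mu_0$.

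We may assume $\mu(u)\le1$. Let $0\ne g\in S_m$ with $m>0$. For large $q$
choose an integer $a$ with $\varepsilon q<am\le2\varepsilon q$. The spaces
\[
 g^{aj}P_e\qquad(0\le j\le n_0,\ 0\le e\le\varepsilon q)
\]
lie in distinct degrees, and their total dimension exceeds
$q^d=\dim S/I_q(y)$. By Step~1, some nonzero $g^{aj}h$ with $h\in P_e$
lies in $I_q(y)\subset\fa_q(y)$. For large $q$ we have
$u(h)\le2C_0(1+\varepsilon q)\le q/2$. Hence $aj\,u(g)\ge q/2$, and
$u(g)/m\ge1/(4n_0\varepsilon)$. This proves the claim.

For $s\in S_m$, apply Lemma~\ref{lem:valuation}(ii) to $cs$ when
$\bar w(cs)$ is finite. The claim gives $\bar w(cs)\ge\mu_0m$ in all
cases. By Lemma~\ref{lem:valuation}(i), $w(c^2s)\ge\mu_0m-d$. With
$B_1=\lceil2d/\mu_0\rceil$ we obtain
\begin{equation}\label{eq:high}
 c^2S_m\subset\fa_{dq}(y)\subset I_q(y)\qquad(m\ge B_1q).
\end{equation}
The constant $B_1$ is independent of $\gamma$ and $\theta$.

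\emph{Step 3: generation in bounded degree.}
By \eqref{eq:high},
$c^2\Lambda\subset\Lambda^{[0,B_1q+2m_0]}+\tau^q\Lambda$. Iterate this
$N=\ell\ord y(c)$ times and use \eqref{eq:conductor}. For $q\ge2Nm_0$ we get
\begin{equation}\label{eq:generation}
 c^{2N}\Lambda\subset\Lambda^{[0,(B_1+1)q]} .
\end{equation}

\emph{Step 4: descent to level $Q$.}
Choose $g\in S_m$ with $m>0$ and $\ord y(g)\le2\delta m$. Take $q=Qq'$
with $q'$ a large power of $p$, and put $a=\lceil q'm_1/m\rceil$. By
\eqref{eq:generation},
\[
 \Lambda':=g^ac^{2N}\Lambda\subset\Lambda^{[am,\;am+(B_1+1)q]} .
\]
The sum of the elementary divisors of $\Lambda/\Lambda'$ is
$q^d\ord y(g^ac^{2N})$. Fix a homogeneous $s\in S$. Map the free module
with basis $x^\nu$, $\nu\in[0,q')^d$, to $\Lambda/\Lambda'$ by
$h\mapsto s^{q'}h$. This free module has rank $(q')^d$. Looking at the
smallest elementary divisor of the kernel, we find $h=\sum a_\nu x^\nu$,
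with some $a_\nu$ a unit, such that
\[
 t^\beta s^{q'}h\in\Lambda',\qquad\beta=Q^d\ord y(g^ac^{2N}).
\]
For this $\nu$, the $(q')^{-1}$-linear map $c\pi_\nu$ induces a map
$J_q(y)\to J_Q(y)$, as in the proof of Lemma~\ref{lem:limits}. It sends
$t^\beta s^{q'}h$ to a unit times $t^{\beta/q'}cs$. Put $B=B_1+m_0+2$ and
$I=[m_1-d,m_1+BQ]$. Tracking degrees gives
\[
 t^{\beta/q'}cs\in\Lambda_Q^I(\gamma_\theta),\qquad
 \limsup_{q'\to\infty}\beta/q'\le2Q^dm_1\delta .
\]
Now let $\delta\to0$. Since $I$ is bounded, \eqref{eq:rescale} shows that
$t^\eta cs\in\Lambda_Q^I(\gamma_{-\alpha(\gamma)})$ for every $\eta>0$.
This $O$-module is finitely generated, hence free, so it contains $cs$.
\end{proof}

\subsection{The positive part is Cartier}

An arc is called \emph{general} if it lies in a sufficiently small fixed
dense open subset of $\Spec S[1/c]$.

\begin{theorem}\label{thm:zariski}
After replacing $L$ by a multiple, there are a normal projective
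birational model $W\to X$ and a Cartier divisor $M$ on $W$ with the
following properties.
\begin{enumerate}
\item[(i)] $\alpha(\gamma)=\ord\gamma(z)-\ord_\gamma M$ for general arcs
$\gamma$.
\item[(ii)] $S_m=H^0(W,mM)z^m$ for all $m$.
\item[(iii)] $\inf\{v(\dv f+mM)/m:0\ne fz^m\in S,\ m>0\}=0$ for every
divisorial valuation $v$ on $W$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $Q>4C_0$, a large integer $b$, and $I=(m_0,b]$. For every arc,
\begin{equation}\label{eq:certificate}
 c\in\Lambda_Q^I(\gamma_\theta)\iff\theta\le-\alpha(\gamma).
\end{equation}
Indeed, membership holds at $\theta=-\alpha(\gamma)$ by
Proposition~\ref{prop:sphere} with $m_1=m_0+d+1$. By \eqref{eq:rescale} it
persists when $\theta$ decreases. Suppose it held for some
$\theta>-\alpha(\gamma)$, and take a rational
$\theta'\in(-\alpha(\gamma),\theta)$. Then \eqref{eq:rescale} would give
$c\in I_Q(\gamma_{\theta'})\subset\fa_Q(\gamma_{\theta'})$, contrary to
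Proposition~\ref{prop:inside}.

Choose homogeneous generators $e_i$, of degrees $n_i\in I$, for
$\bigoplus_{m\in I}S_m$ over the ring of $Q$-th powers of $S_0$. For large
$b$ they span every $J_Q(y)$, since the elements $c^Qx^\nu$ have degrees
in $I$. For a set $\sigma$ of $Q^d-1$ of these generators, let
$D_\sigma(f)\in S[1/c]$ be the determinant of $(f,\sigma)$ in the basis
$x^\nu$ of $K/K^Q$. By \eqref{eq:coordinates}, $y(D_\sigma(f))$ is the
corresponding determinant in $J_Q(y)$. Cramer's rule, applied to a basis
of $\Lambda_Q^I(y)$ chosen among the $e_i$, gives
\[
 c\in\Lambda_Q^I(y)\iff
 \ord y(D_\sigma(c))\ge\min_i\ord y(D_\sigma(e_i))
 \quad\text{for all }\sigma .
\]
When $D_\sigma(c)\ne0$, the quotient $D_\sigma(e_i)/D_\sigma(c)$ is
homogeneous of degree $n_i-m_0>0$. Thus \eqref{eq:certificate} becomes,
for general arcs,
\begin{equation}\label{eq:maxmin}
 \alpha(\gamma)=\max_\sigma\min_i
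 \frac{\ord\gamma\bigl(D_\sigma(e_i)/D_\sigma(c)\bigr)}{n_i-m_0},
\end{equation}
where terms with a zero determinant are omitted.

Let $N$ be a common multiple of the $n_i-m_0$, and write
\[
 \bigl(D_\sigma(e_i)/D_\sigma(c)\bigr)^{N/(n_i-m_0)}=f_{\sigma i}z^N .
\]
Choose $W$ so that all ratios of the $f_{\sigma i}$ define morphisms to
$\PP^1$. Their divisors are then locally totally ordered. Hence
$M=-\max_\sigma\min_i\dv f_{\sigma i}$ is Cartier. Replacing $L$ by $NL$
and $z$ by $z^N$ turns \eqref{eq:maxmin} into (i).

Let $v=\ord_E$ and $0\ne f\in H^0(X,mL)$. Take a general arc with
$\gamma(z)=1$ meeting $E$ transversally at a general point. Then
$\ord\gamma(f)=v(f)$ and $\ord_\gamma M=v(M)$, and
$\ord\gamma(f')\ge v(f')$ for all sections $f'$ of multiples of $L$.
Hence (i) gives $\inf v(f)/m=-v(M)$, which is (iii). It follows that
$S_m\subset H^0(W,mM)z^m$, and that $M$ is at most the pullback of $L$.
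This proves (ii).
\end{proof}

From now on $L$ is this multiple. We choose $x_i$ and $c$ anew, so that all
the preceding results apply to its section ring.

\section{Complete curves in the total space}\label{sec:curves}

Choose a smooth projective alteration $Y\to W$, and denote the pullback of
$M$ again by $M$. Put
\[
 T=\Spec_Y\bigoplus_{m\ge0}\cO_Y(mM)\ \subset\
 \PP=\PP_Y(\cO_Y\oplus\cO_Y(M)).
\]
Let $T^\times$ be the complement of the zero section in $T$, let
$Y_\infty=\PP\setminus T$, and let $\xi$ be the class of $Y_\infty$. Then
$\xi|_{Y_\infty}=M$, $S\subset\cO(T)$ and
$\bigoplus_{m\le b}S_m\subset H^0(\PP,b\xi)$. A subscript $V$ denotes
restriction over a closed subset $V\subset Y$.

\subsection{Linear systems with small multiplicity at infinity}

\begin{lemma}\label{lem:roots}
Let $U$ be smooth of dimension $e$ and projective over an affine variety.
There is a very ample $H_U$ such that the following holds for all large
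$q$. Given a line bundle $\mathcal L$ and a set of sections of
$\mathcal L^q$, there is an ideal $\mathfrak r$ such that
\begin{enumerate}
\item[(i)] $\mathfrak r\otimes\mathcal L(H_U)$ is globally generated;
\item[(ii)] $\mathfrak r$ is trivial where some given section has
multiplicity less than $q$;
\item[(iii)] $\mathfrak r\subset\fm_x^a$ if all of them have multiplicity
at least $q(a+e)$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak r$ be generated by the images of the sections under all
local $q^{-1}$-linear maps. Parts (ii) and (iii) are immediate in local
coordinates. Take $H_U=K_U+(e+1)A$ with $A$ sufficiently ample, and let
$\varphi$ be the $q$-th power Frobenius. The sheaf
\[
 \mathcal Hom(\varphi_*\cO_U,\cO_U)(H_U)=\varphi_*\cO_U(K_U+q(e+1)A)
\]
is $0$-regular with respect to $A$ for large $q$, by Serre vanishing. It
is therefore globally generated, which gives (i).
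\end{proof}

Let $\kappa_m$ be the largest multiplicity, at a closed point of $Y$, of
the linear system $S_m\subset H^0(Y,mM)$. The order at a closed point of
$Y$ restricts to a multiple of a divisorial valuation on $W$. By
Theorem~\ref{thm:zariski}(iii), for any point and any $\varepsilon>0$,
some $s\in S_m$ has multiplicity less than $\varepsilon m$ there, and hence
nearby. Quasi-compactness, products of sections and $S_1\ne0$ give
$\kappa_m/m\to0$. For fixed $m$ and large $q$ we thus have
$\kappa_{qm}<q$. By Lemma~\ref{lem:roots}, $mM+H_Y$ is globally generated
for every $m$. Hence $M$ and $\xi$ are nef.

For a closed point $y\in T^\times$, choose a general arc
$\gamma\colon\Spec k[[t]]\to T$ through $y$. Theorem~\ref{thm:zariski}(i)
gives $\alpha(\gamma)=0$, and Lemma~\ref{lem:limits}(iii) gives
$w_\gamma\le\mult_y$. Reducing Proposition~\ref{prop:sphere} modulo $\fm$,
we obtain
\begin{equation}\label{eq:congruence}
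 cS\subset\fa_Q(\gamma)+\sum_{m_1-d\le m\le m_1+BQ}S_m .
\end{equation}
Consider the linear system
\[
 \mathcal L_Q=\fa_Q(\gamma)\cap\bigoplus_{m\le2BQ}S_m
 \subset H^0(\PP,2BQ\,\xi).
\]
Apply \eqref{eq:congruence} with $m_1=0$. For each $g\in S_{2BQ-m_0}$ it
gives a member of $\mathcal L_Q$ restricting to $cg$ on $Y_\infty$.
Therefore
\begin{equation}\label{eq:systems}
 \mult_y\mathcal L_Q\ge Q,\qquad
 \max_{x\in Y_\infty}\mult_x\mathcal L_Q=o(Q)\quad(Q\to\infty).
\end{equation}

\subsection{Existence and boundedness of complete curves}

\begin{proposition}\label{prop:curves}
Let $V\subset Y$ be a complete subvariety of positive dimension on which
$M$ is not big. Then every closed point $y\in T_V^\times$ lies on a
complete curve in $T_V$.
\end{proposition}

\begin{proof}
Put $e=\dim\PP_V$. Then $\xi^e\cdot\PP_V=M^{e-1}\cdot V=0$. By
\eqref{eq:systems}, we can choose $q=q(Q)$ larger than the multiplicity of
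$\mathcal L_Q$ along $Y_\infty$, with $q\to\infty$ and $N=Q/q\to\infty$.
Lemma~\ref{lem:roots} gives an ideal $\mathfrak r\subset\fm_y^{N-d}$,
trivial along $Y_\infty$, such that $\mathfrak r(2BN\xi+H_\PP)$ is
globally generated. If $y$ were isolated in the zero set of $\mathfrak r$
on $\PP_V$, B\'ezout's inequality would give
\[
 (N-d)^e\le(2BN\xi+H_\PP)^e\cdot\PP_V=O(N^{e-1}).
\]
This fails for large $Q$. So the zero set contains a curve through $y$ in
$\PP_V$. That curve misses $Y_\infty$.
\end{proof}

Two closed points of $T$ are \emph{linked} if they are equal or lie on a
connected complete curve in $T$. The zero section has class $-M$ on $T$.
As $M$ is nef, a connected complete curve in $T$ is either contained in
the zero section or disjoint from it.

\begin{lemma}\label{lem:izumi}
If $y,y'$ are linked, there is a constant $C$ with
$\mult_yf\le C\mult_{y'}f$ for all $0\ne f\in\cO(T)$.
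\end{lemma}

\begin{proof}
We may assume that both points lie on an irreducible complete curve, with
normalization $\Gamma$. Let $a\le\mult_{y'}f$ be the multiplicity of $f$
at a general point of the curve. The Taylor term of order $a$ is a nonzero
section of $\operatorname{Sym}^a\Omega_T|_\Gamma$. It vanishes to order at
least $\mult_yf-a$ at a point over $y$. Embed $\Omega_T|_\Gamma$ in a sum
of copies of an ample line bundle $\mathcal A$. Then
$\mult_yf-a\le a\deg\mathcal A$.
\end{proof}

\begin{proposition}\label{prop:bounded}
The points linked to a given closed point $y\in T$ lie in a complete
closed subset of $T$.
\end{proposition}

\begin{proof}
All these points lie over one closed point of $Z$. The assertion is then
clear on the zero section, so let $y\in T^\times$ and choose $\gamma$ as
above. Put $\varepsilon=1/(2C_0)$ and $\delta=\varepsilon^d/(4\,d!)$. We
claim that every $y'$ linked to $y$ satisfies
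\begin{equation}\label{eq:gap}
 \mult_{y'}f\ge\delta j\qquad(f\in\fa_j(\gamma),\ j\ge1).
\end{equation}
Granting this, $y'$ lies in the closed set
$\{\mult\mathcal L_Q\ge\delta Q\}\subset\PP$. By \eqref{eq:systems}, this
set misses $Y_\infty$ for large $Q$, and the proposition follows.

Suppose that $f\in\fa_j(\gamma)$ violates \eqref{eq:gap}. Choose a general
arc $\gamma'$ through $y'\in T^\times$ with
$\ord\gamma'(f)=\mult_{y'}f$. The ideals
\[
 \mathfrak c_n=\sum_{i+i'=n}\fa_i(\gamma)\cap\fa_{i'}(\gamma')
\]
are decreasing and multiplicative. By Lemma~\ref{lem:limits}(i), they
define a $2d$-admissible filtration $w$ dominating $w_\gamma$ and
$w_{\gamma'}$.

Assume first that $\bar w(c)<\infty$, and let $u\ge w$ be given by
Lemma~\ref{lem:valuation}(ii). By \eqref{eq:congruence} with $m_1=Q+d$,
the element $c$ is congruent modulo $\fa_Q(\gamma)$ to a sum of elements
of degree at least $Q$. Thus $u(c)\ge Q\min(1,\mu(u))$ for every $Q$, and
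$\mu(u)=0$.

For $q\ge j$, the element $f_q=f^{\lceil q/j\rceil}$ lies in
$\fa_q(\gamma)$ and has $\ord\gamma'(f_q)\le2\delta q$. On the free
$k[[t^q]]$-module of Lemma~\ref{lem:limits}(ii) for $\gamma'$, it acts with
determinant $\gamma'(f_q)^{q^d}$. Hence
\[
 \dim S/\bigl(f_qS+I_q(\gamma')\bigr)\le q^{d-1}\ord\gamma'(f_q)
 <(\varepsilon q)^d/d! .
\]
So $\mathfrak c_q$ contains a nonzero $h\in P$ of degree at most
$\varepsilon q$. Then $q\le u(h)\le C_0+q/2$, which is false for large $q$.

Therefore $\bar w(c)=\infty$. For any integer $E>\mult_{y'}c$ there is $N$
with $c^N\in\mathfrak c_{2EN}$. We can then write $c^N=f_1+f_2$ with
$f_1\in\fa_{EN}(\gamma)$ and $f_2\in\fa_{EN}(\gamma')$. It follows that
$\mult_yf_1\ge EN$, while $\mult_{y'}f_1=N\mult_{y'}c$. For large $E$ this
contradicts Lemma~\ref{lem:izumi}.
\end{proof}

\section{Proof of the finite generation theorem}\label{sec:proof}

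\subsection{A criterion for semiampleness}

We use three results in characteristic $p$.
\begin{enumerate}
\item[(K1)] A nef line bundle on a projective scheme is semiample if it is
semiample on its reduced exceptional locus. This locus is the closure of
the union of the positive-dimensional subvarieties on which the bundle is
not big. For a nef and big bundle on a variety it is a proper subset.
Also, semiampleness can be tested on the reduced scheme \cite{Keel}.
\item[(K2)] A finite set-theoretic equivalence relation on a reduced
$k$-scheme $U$ of finite type has a geometric quotient: a finite morphism
to an algebraic space whose fibers are the classes
\cite[Theorem~6]{KolQuot}. If $U$ is affine, the quotient is affine of
finite type, by the theorems of Chevalley and Artin--Tate.
\item[(K3)] Over an uncountable field, a line bundle is semiample relative
to a projective morphism of schemes of finite type if it is semiample on
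every closed fiber \cite[Theorem~1.2]{CT}.
\end{enumerate}

\begin{proposition}\label{prop:criterion}
Let $k$ be uncountable, let $V$ be a reduced projective $k$-scheme, and let
$M$ be nef on $V$. Define $T_V\subset\PP_V$ as above. Assume that
\begin{enumerate}
\item[(a)] the points linked to any closed point of $T_V$ lie in a complete
closed subset;
\item[(b)] if $V'\subset V$ is a positive-dimensional subvariety on which
$M$ is not big, every closed point of $T_{V'}^\times$ lies on a complete
curve in $T_{V'}$.
\end{enumerate}
Then $M$ is semiample.
\end{proposition}

\begin{proof}
The bundle $M$ is semiample if and only if $T_V$ is proper over an affine
scheme of finite type. For the nontrivial direction, a proper morphism is
nonconstant on each line of $T_V\to V$. So some homogeneous function of
positive degree is nonzero on that line.

Both hypotheses pass to closed subsets, and we use Noetherian induction.
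If $V$ is irreducible and $M$ is big, apply (K1). Otherwise let $V'$ be
the disjoint union of the components when $V$ is reducible, and a reduced
ample divisor when $V$ is irreducible. By induction there is a proper
surjection $g\colon T_{V'}\to U$ with connected fibers, where $U$ is
reduced and affine.

We construct a closed set $\Gamma\subset T_V\times T_{V'}$, proper over
both factors and surjective onto $T_V$, which consists of pairs of points
linked in $T_V$. In the reducible case take the graph of the natural map.
In the irreducible case, consider the pairs of points of $\PP_V$ lying on
a connected curve of bounded degree and of $\xi$-degree zero. They form a
closed set, by projectivity of the Chow variety. Since $\xi$ is nef, such
a curve lies either in $T_V$ or at infinity. The part of this set in
$T_V\times T_V$ is therefore proper over both factors. By (b) and
uncountability, it surjects onto $T_V$ when the degree bound is large.
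Every complete curve in $T_V$ meets $T_{V'}$, because $V'$ is ample. We
take for $\Gamma$ the intersection with $T_V\times T_{V'}$.

Let $\Gamma'\subset T_V\times U$ be the image of $\Gamma$. Let
$R\subset U\times U$ be the union of the diagonal and the image of
$\Gamma'\times_{T_V}\Gamma'$. It is symmetric, and it is proper, hence
finite, over both factors. All points of $T_{V'}$ above one class of the
equivalence relation generated by $R$ are linked in $T_V$. By (a) they lie
in a complete set, whose image in $U$ is finite. So all classes of closed
points are finite.

The constructible sets $U_n=\{u:R^{n+1}(u)\ne R^n(u)\}$ are decreasing, so
their closures stabilize. If the limit were nonempty, uncountability would
give a closed point in every $U_n$, and its class would be infinite. Thus
$R^n$ is an equivalence relation for large $n$, and it is finite. Let
$U\to U'$ be its quotient, given by (K2).

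The reduced image $\Gamma''\subset T_V\times U'$ of $\Gamma'$ is proper
over $U'$. Its projection to $T_V$ is finite and bijective on closed
points, so it is a universal homeomorphism. For large $q$, the $q$-th
powers of functions on $U'$ therefore descend to $T_V$. They define a
proper morphism from $T_V$ to an affine scheme of finite type.
\end{proof}

\subsection{The big case and the general case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace $\Delta$ by $(1-\varepsilon)\Delta+\varepsilon\Delta_0$, and $H_i$
by $H_i+\varepsilon(\Delta-\Delta_0)$. For small $\varepsilon$ the new
$H_i$ are ample, and the new pair is uniformly klt by
Propositions~\ref{prop:density} and~\ref{prop:uklt}. By
Corollary~\ref{cor:permanence}(ii) and faithful flatness, we may assume
that $k$ is uncountable. We may also pass to Veronese subrings, which does
not affect finite generation of section rings.

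Suppose first that $s=1$ and $L=L_1$ is big. We are in the setting of
Section~\ref{ssec:setup}. By Propositions~\ref{prop:curves}
and~\ref{prop:bounded}, the criterion applies to every reduced closed
fiber of $Y\to Z$. By (K1) and (K3), $M$ is semiample on $Y$. It is then
semiample on the normal variety $W$, by taking norms. By
Theorem~\ref{thm:zariski}(ii), $S$ is finitely generated.

Next let $s=1$ and $L$ be arbitrary, with $L/r=K_X+\Delta+H$. For a very
ample divisor $A$, consider
\[
 \pi\colon X'=\Spec_X\bigoplus_{j\ge0}\cO_X(jA)\to X,\qquad
 Z'=\Spec\cO(X').
\]
The morphism $X'\to Z'$ is projective and birational, so $\pi^*L$ is big.
The zero section $E$ satisfies $E\sim-\pi^*A$ and
$K_{X'}+E\sim\pi^*K_X$. Hence
\[
 \pi^*L/r\sim_\Q K_{X'}+\pi^*\Delta+(1-\varepsilon)E
 +\pi^*(H-\varepsilon A).
\]
For small $\varepsilon$ the last term is ample, and the pair is uniformly
klt by Corollary~\ref{cor:permanence}(iii). The big case shows that
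\begin{equation}\label{eq:bigraded}
 \bigoplus_{m,j\ge0}H^0(X,mL+jA)
\end{equation}
is finitely generated. The section ring of $L$ is a quotient of this ring.

For general $s$, we may assume that $L_i\sim_\Q r(K_X+\Delta+H_i)$ with a
common $r$. Let $\pi\colon X'=\PP_X(\bigoplus\cO_X(L_i))\to X$, with
tautological class $\xi'$, and let $E$ be the sum of the coordinate
hyperplanes. Then $K_{X'}+E\sim\pi^*K_X$, and
\[
 \xi'/r\sim_\Q K_{X'}+\pi^*\Delta+(1-\varepsilon)E+H',\qquad
 H'=\xi'/r-\pi^*(K_X+\Delta)+\varepsilon E .
\]
The divisor $H'$ is ample for small $\varepsilon$, because each $H_i$ is
ample. The pair is uniformly klt by repeated use of
Corollary~\ref{cor:permanence}(iii). The section ring of $\xi'$ is the
ring in the theorem, so the case $s=1$ finishes the proof.
\end{proof}

\section{Stable models and the remaining questions}\label{sec:consequences}

\subsection{Adjoint divisors}

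\begin{proof}[Proof of Corollary~\ref{cor:mmp}]
For (i), Kodaira's lemma and Corollary~\ref{cor:permanence}(i) reduce us
to the case where $D-(K_X+\Delta)$ is ample. Let $L$ be a Cartier multiple
of $D$, and choose bihomogeneous generators of \eqref{eq:bigraded}. Fix a
closed point $x$. The bidegrees of the generators not vanishing at $x$
span a closed cone. This cone contains every $(m,j)$ with $j>0$, since
$mL+jA$ is ample. It therefore contains $(1,0)$, and some multiple of $L$
has a section not vanishing at $x$. For (ii), use the same argument at the
generic point, where $mL+jA$ is big for $j>0$.

For (iii), write $K_X+\Delta\sim_\Q H+E$ with $H$ ample and $E\ge0$. Then
\[
 (1+\varepsilon)(K_X+\Delta)\sim_\Q K_X+\Delta+\varepsilon E+\varepsilon H,
\]
so the log canonical ring is finitely generated. Let $(X',\Delta')$ be the
log canonical model. On a common normal model, the pullback of
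$K_X+\Delta$ is that of $K_{X'}+\Delta'$ plus an effective divisor. Hence
\begin{equation}\label{eq:increase}
 A_{X',\Delta'}(v)\ge A_{X,\Delta}(v)\quad\text{for all }v,
\end{equation}
and Proposition~\ref{prop:uklt} applies. A flip is the log canonical model
over the base of a flipping contraction.

For (iv), write $\varepsilon D=K_X+\Delta+(\varepsilon D-K_X-\Delta)$. The
last term is ample for small $\varepsilon$.
\end{proof}

\subsection{Locally stable families}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
We may assume that $C$ is affine. Let $v$ be a nontrivial valuation on
$X$. If its center dominates $C$, that center is a smooth point, so
$A_{X,0}(v)>0$. If it lies over a closed point $c$,
Proposition~\ref{prop:density} gives
\[
 A_{X,0}(v)=A_{X,X_c}(v)+v(X_c)\ge v(X_c)>0 .
\]
Thus $(X,0)$ is uniformly klt, and Corollary~\ref{cor:mmp}(iii) produces
$X^{\mathrm{can}}$. Both fibers are pulled back from $c$. Subtracting their
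common value in \eqref{eq:increase} shows that
$(X^{\mathrm{can}},X^{\mathrm{can}}_c)$ is log canonical.

Finally, suppose that $X'=X\times_CC'$ is locally stable over $C'$. Then
$X'$ is normal and $K_{X'/C'}$ is the pullback of $K_{X/C}$. By flat base
change, a Veronese subring of its relative canonical ring is the pullback
of that of $X$. Taking $\Proj$ gives the last assertion.
\end{proof}

In particular, suppose that all Frobenius pullbacks of $X\to C$ are locally
stable. Then the criterion of \cite[Theorem~1.1]{HZ} shows that
$X^{\mathrm{can}}\to C$ remains locally stable, with relatively ample
canonical divisor, after every finite base change of smooth curves.

\subsection{What is not proved}

We have not shown, without resolution of singularities, that every klt
pair is uniformly klt. By Proposition~\ref{prop:uklt}, this amounts to
excluding a nontrivial real valuation of log discrepancy zero over a klt
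pair. We also make no assertion about termination of arbitrary sequences
of flips.

Theorem~\ref{thm:stable} reduces the existence of a stable model, in every
dimension, to the existence of a locally stable model after a finite base
change. The latter problem is not settled here. Even when the stable model
exists, its special fiber is not claimed to be $S_2$. That property can
fail for stable families in characteristic $p$ \cite{KolThree}.

\begin{thebibliography}{BCHM10}

\bibitem[BP26]{BP} M.~Benozzo and Q.~Posva, \emph{Base-change of locally
stable families in positive characteristic}, arXiv:2607.22106.

\bibitem[Ber90]{Ber} V.~G.~Berkovich, \emph{Spectral theory and analytic
geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[Bir16]{Bir} C.~Birkar, \emph{Existence of flips and minimal models
for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

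\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BW17]{BW} C.~Birkar and J.~Waldron, \emph{Existence of Mori fibre
spaces for 3-folds in char $p$}, Adv. Math. \textbf{313} (2017).

\bibitem[BMS08]{BMS} M.~Blickle, M.~Musta\c t\u a and K.~E.~Smith,
\emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J.
\textbf{57} (2008).

\bibitem[Can17]{Can} E.~Canton, \emph{Berkovich log discrepancies in
positive characteristic}, arXiv:1711.03002.

\bibitem[CL12]{CL} P.~Cascini and V.~Lazi\'c, \emph{New outlook on the
minimal model program, I}, Duke Math. J. \textbf{161} (2012).

\bibitem[CT20]{CT} P.~Cascini and H.~Tanaka, \emph{Relative semi-ampleness
in positive characteristic}, Proc. Lond. Math. Soc. \textbf{121} (2020);
arXiv:1706.04845.

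\bibitem[CTX15]{CTX} P.~Cascini, H.~Tanaka and C.~Xu, \emph{On base point
freeness in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{48} (2015).

\bibitem[dJ96]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and
alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[DS14]{DS} S.~Donaldson and S.~Sun, \emph{Gromov--Hausdorff limits
of K\"ahler manifolds and algebraic geometry}, Acta Math. \textbf{213}
(2014).

\bibitem[GR03]{GR} O.~Gabber and L.~Ramero, \emph{Almost ring theory},
Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[HW22]{HW5} C.~D.~Hacon and J.~Witaszek, \emph{The minimal model
program for threefolds in characteristic 5}, Duke Math. J. \textbf{171}
(2022).

\bibitem[HW23]{HW4} C.~D.~Hacon and J.~Witaszek, \emph{On the relative
minimal model program for fourfolds in positive and mixed characteristic},
Forum Math. Pi \textbf{11} (2023), e10.

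\bibitem[HX15]{HX} C.~D.~Hacon and C.~Xu, \emph{On the three dimensional
minimal model program in positive characteristic}, J. Amer. Math. Soc.
\textbf{28} (2015).

\bibitem[HaW02]{HaraW} N.~Hara and K.-i.~Watanabe, \emph{$F$-regular and
$F$-pure rings vs.\ log terminal and log canonical singularities},
J. Algebraic Geom. \textbf{11} (2002).

\bibitem[HZ20]{HZ} Z.~Hu and R.~Zong, \emph{On base change of local
stability in positive characteristics}, arXiv:2001.04083, version dated
November 2026.

\bibitem[JS26]{JS} \emph{Report on the first Jane Street Math+AI Workshop},
arXiv:2612.50916.

\bibitem[Kee99]{Keel} S.~Keel, \emph{Basepoint freeness for nef and big line
bundles in positive characteristic}, Ann. of Math. \textbf{149} (1999).

\bibitem[Kol12]{KolQuot} J.~Koll\'ar, \emph{Quotients by finite equivalence
relations}, with an appendix by C.~Raicu, in \emph{Current developments in
algebraic geometry}, MSRI Publ. 59, 2012; arXiv:0812.3608.

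\bibitem[Kol23a]{KolFam} J.~Koll\'ar, \emph{Families of varieties of general
type}, Cambridge Tracts in Math. 231, 2023.

\bibitem[Kol23b]{KolThree} J.~Koll\'ar, \emph{Families of stable 3-folds in
positive characteristic}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7}
(2023).

\bibitem[Mus13]{Mus} M.~Musta\c t\u a, \emph{The non-nef locus in positive
characteristic}, in \emph{A celebration of algebraic geometry}, Clay Math.
Proc. 18, 2013.

\bibitem[Tem16]{Tem} M.~Temkin, \emph{Metrization of differential pluriforms
on Berkovich analytic spaces}, in \emph{Nonarchimedean and tropical
geometry}, Springer, 2016.

\bibitem[Wal26]{Wal} J.~Waldron, \emph{The cone theorem for effective
fourfold pairs in characteristic $p>5$}, arXiv:2608.14236.

\bibitem[XZ21]{XZ} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of
the normalized volume function}, Camb. J. Math. \textbf{9} (2021).

\end{thebibliography}
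\end{document}
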